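\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\val}{val}
\newcommand{\af}{\mathfrak a}
\newcommand{\bfr}{\mathfrak b}
\newcommand{\cfr}{\mathfrak c}
\newcommand{\df}{\mathfrak d}
\newcommand{\sfr}{\mathfrak s}
\newcommand{\AAA}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
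\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Null}{\mathcal N}
\newcommand{\Meager}{\mathcal M}

\title[Small $\bfr$ and $\sfr$ without small mad families]{Small bounding and splitting numbers without small mad families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The almost disjointness number $\af$ is the least size of an infinite maximal almost disjoint family. It was recently shown that $\df=\aleph_1$ implies $\af=\aleph_1$. Brendle and Raghavan asked whether the weaker assumption $\bfr=\sfr=\aleph_1$ is enough.

We show that it is not: $\bfr=\sfr=\aleph_1<\af=\aleph_2$ is consistent relative to ZFC. In the same model $\cov^*(\cZ)=\aleph_2$ for the density zero ideal $\cZ$, so ZFC does not prove $\cov^*(\cZ)\le\bfr$ either.
\end{abstract}

\maketitle

\section*{Introduction}

How many infinite subsets of $\omega$, any two with finite intersection, does it take until no further set can be added? An infinite family of this kind is called \emph{mad} (maximal almost disjoint). A mad family cannot be countable, and the least possible size is called $\af$.

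Three other characteristics will be relevant (see~\cite{Blass} for background):
\begin{itemize}
\item $\bfr$, the least size of an unbounded family in $(\omega^\omega,\le^*)$.
\item $\df$, the least size of a dominating family.
\item $\sfr$, the least size of a family of sets such that every infinite subset of $\omega$ is split into two infinite parts by one of them.
\end{itemize}
ZFC proves $\bfr\le\af$ and $\bfr,\sfr\le\df$.

For Cicho\'n's diagram it has long been known which assignments of $\aleph_1$ and $\aleph_2$ are consistent. Goldstern, Kellner, Mej\'ia and Shelah~\cite{GKMS} obtained ten different values without large cardinals, and asked which further classical characteristics can be included. They added $\sfr$ in~\cite{GKMS2}. For $\af$, however, even the picture with two values has been incomplete.

Shelah~\cite{Sh84} proved the consistency of $\aleph_1=\bfr<\af=\sfr=\aleph_2$ and of $\aleph_1=\af<\sfr=\aleph_2$. Further models of $\aleph_1=\bfr<\af$ were found in~\cite{Br98,GK}. Iterations along templates give $\df<\af$ and $\sfr<\bfr<\af$, but with $\bfr\ge\aleph_2$, see~\cite{Sh04,FM}. In the other direction, Pelayo G\'omez~\cite{PG} recently solved Roitman's problem by proving that $\df=\aleph_1$ implies $\af=\aleph_1$.

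One assignment of $\aleph_1$ and $\aleph_2$ to the four characteristics remains. It is the subject of a question of Brendle and Raghavan~\cite{BR}:
\begin{quote}
Does $\bfr=\sfr=\aleph_1$ imply $\af=\aleph_1$?
\end{quote}
For a negative answer one has to destroy mad families while adding neither dominating nor unsplit reals. This was known to be possible for special families, notably the Shelah--Stepr\=ans families, see~\cite{BGHR}. We do it for all of them, and obtain (Theorem~\ref{thm:main}):
\begin{quote}
If ZFC is consistent, then so is $\bfr=\sfr=\aleph_1<\af=\cov^*(\cZ)=\cfr=\aleph_2$.
\end{quote}
Here $\cZ$ is the ideal of sets of asymptotic density zero, and $\cov^*(\cZ)$ is the least size of a subfamily of $\cZ$ such that every infinite set has infinite intersection with one of its members~\cite{HH}. Raghavan and Shelah~\cite{RS} proved $\cov^*(\cZ)\le\df$, and Raghavan~\cite{Rag} improved this bound. The problem whether $\cov^*(\cZ)\le\bfr$ is listed as open in~\cite{Cie}; our model answers it negatively.

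We first build a finitely additive measure on $\omega$ that vanishes on the given family. We then force with Mathias-type conditions whose infinite part $B$ has positive measure. At finitely many ordinals $\delta<\omega_1$, a condition promises that $B$ contains many pairs of points which lie on opposite sides of a fixed set $S_\delta$, but look alike to everything enumerated before $\delta$. Seen from a countable model, the part of a condition above the model behaves like a random subset of $\omega$, which we call a \emph{marking}. We admit markings into the conditions, and get properness from compactness. The main step is to choose the pairs at $\delta$ so that no marking from the model can forbid them.

Several ingredients are borrowed. Block splitting is due to Kamburelis and W\k{e}glorz~\cite{KW}, and its preservation is modeled on the treatment of tail splitting in~\cite{BR}. The measure is built like Mokobodzki's medial limit~\cite{Mey}, with an argument in the style of Pt\'ak~\cite{Ptak} and a case distinction similar to the one in~\cite{Sh84,Br98}. Iterated relative products are used as in Host's cube measures~\cite{Host}. We also adapt de Finetti's averaging argument, the energy increment method, and the idea of a canonical base from stability theory. The side conditions are those of Todor\v{c}evi\'c~\cite{Tod}, in the form given by Asper\'o and Mota~\cite{AM}.

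Apart from basic proper forcing and measure theory, the proof of the main result uses only two quoted results, Theorem~\ref{thm:pic} and Lemma~\ref{lem:sym}.

\bigskip

Annotated contents:
\begin{itemize}
\item[S.~\ref{sec:iter}] We isolate the property that keeps $\bfr$ and $\sfr$ small, and show that it can be iterated.
\item[S.~\ref{sec:measure}] We construct the measure.
\item[S.~\ref{sec:mark}] We introduce a group of symmetries of the measure, and the markings.
\item[S.~\ref{sec:level}] We construct the levels, which supply the pairs mentioned above.
\item[S.~\ref{sec:forcing}] We define the forcing that destroys one mad family.
\item[S.~\ref{sec:main}] We prove the main result.
\item[S.~\ref{sec:var}] We draw some consequences for other characteristics.
\item[S.~\ref{sec:q}] We state two questions that the method does not settle.
\end{itemize}

\section{Block splitting and countable support iterations}\label{sec:iter}

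Stronger conditions are smaller, and ``almost all'' means ``all but finitely many''. We write $\delta_M:=M\cap\omega_1$, and $S^0:=S$, $S^1:=\omega\setminus S$. The letter $\chi$ denotes a sufficiently large regular cardinal. Fix a sequence $\bar S=(S_\delta)_{\delta<\omega_1}$ of subsets of $\omega$.

\begin{definition}
\begin{itemize}
\item $S$ \emph{splits} $M$ if for every sequence $(b_n)_{n<\omega}\in M$ of nonempty finite subsets of $\omega$ with $\min b_n\to\infty$, and each $i<2$, infinitely many $b_n$ are contained in $S^i$.
\item A forcing $P$ is \emph{$\bar S$-proper} if for every countable $M\preccurlyeq H(\chi)$ containing $P$ and $\bar S$, and every $p\in P\cap M$, there is an $(M,P)$-generic $q\le p$ with the following property: if $S_{\delta_M}$ splits $M$, then $q$ forces that it splits $M[G]$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:iter}
Countable support iterations of $\bar S$-proper forcings are $\bar S$-proper.
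\end{lemma}

\begin{proof}
Properness is preserved, so assume that $S:=S_{\delta_M}$ splits $M$. For $\alpha\in M$, call $q\in P_\alpha$ \emph{good} if it is $(M,P_\alpha)$-generic and forces that $S$ splits $M[G_\alpha]$. As in the usual proof (see~\cite{Abr}), we show by induction on $\beta\in M$: if $\alpha\in M\cap\beta$ and a good $q\in P_\alpha$ forces $\dot p\in P_\beta\cap M$ and $\dot p{\restriction}\alpha\in G_\alpha$, then some good $q^+\in P_\beta$ with $q^+{\restriction}\alpha=q$ forces $\dot p\in G_\beta$.

Successor steps follow from the definition, since $\delta_{M[G_\alpha]}=\delta_M$. At a limit $\beta$, the usual proof takes $(\alpha_n)$ cofinal in $M\cap\beta$ and builds good $q_n\in P_{\alpha_n}$, together with names for a decreasing sequence of $p_n\in P_\beta\cap M$ with $p_n{\restriction}\alpha_n\in G_{\alpha_n}$. We add one step. List all triples $(\dot b,i,k)$, where $\dot b\in M$ is a $P_\beta$-name for a sequence as in the definition, $i<2$ and $k<\omega$, and consider the $n$-th triple.

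Work in $V[G_{\alpha_n}]$ below $q_n$. Take $p'\le p_n$ in $M$ and in the $n$-th dense open set of $M$, with $p'{\restriction}\alpha_n\in G_{\alpha_n}$. In $M[G_{\alpha_n}]$, choose for every $m$ a finite set $c_m$ with $\min c_m\ge m$ and a condition $p^m\le p'$, with $p^m{\restriction}\alpha_n\in G_{\alpha_n}$, that forces $c_m$ to be a term of $\dot b$. Some $c_m$ with $m\ge k$ is contained in $S^i$. Set $p_{n+1}:=p^m$, which is in $M$ because $q_n$ is generic. The union of the $q_n$ forces all $p_n$ into $G_\beta$, and so it is good.
\end{proof}

Our iterands will have size $\aleph_2$. For the chain condition we use the following property of a forcing $P$:
\begin{itemize}
\item[$(*)$] Let $N_0,N_1\preccurlyeq H(\chi)$ be countable and contain $P$, let $\Psi:N_0\to N_1$ be an isomorphism fixing $N_0\cap N_1$ pointwise, and let $p\in P\cap N_0$. Then some $q\le p,\Psi(p)$ is generic for $N_0$ and $N_1$, and forces $r\in G\leftrightarrow\Psi(r)\in G$ for all $r\in P\cap N_0$.
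\end{itemize}
Shelah's $\aleph_2$-p.i.c.\ requires this conclusion only for certain pairs of models, so it follows from $(*)$.

\begin{theorem}[{\cite[Ch.~VIII, \S2]{PIF}}]\label{thm:pic}
Assume CH, and let $(P_\alpha,\dot Q_\alpha)_{\alpha<\omega_2}$ be a countable support iteration of proper forcings with the $\aleph_2$-p.i.c. Then $P_\alpha$ is $\aleph_2$-cc for $\alpha\le\omega_2$, and forces CH for $\alpha<\omega_2$.
\end{theorem}

\section{The measure}\label{sec:measure}

In Sections~\ref{sec:measure}--\ref{sec:forcing} we assume CH. We fix a bijection $e:\omega_1\to H(\omega_1)$ and an ideal $\cI$ which is either $\cZ$, or generated by the finite sets and an infinite almost disjoint family $\mathcal A$.

A \emph{weight} is a finitely supported probability measure $m$ on $\omega$. We write $m(f)$ for the integral of $f$. A \emph{block sequence} is a sequence $\bar m=(m_l)_{l<\omega}$ of weights with $\max\supp m_l<\min\supp m_{l+1}$. A set or sequence $K$ of weights is \emph{free} if $\inf_{m\in K}m(A)=0$ for every $A\in\cI$.

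We distinguish two cases.
\begin{itemize}
\item[(I)] Some block sequence satisfies $m_l(A)\to0$ for all $A\in\cI$. Let $\bar m^0$ be such a sequence. This case includes $\cZ$, by the uniform weights on $[2^l,2^{l+1})$.
\item[(II)] Otherwise, let $\bar m^0$ be the sequence of point masses.
\end{itemize}
In both cases $\bar m^0$ is free. From now on, we only use weights that are convex combinations of terms of $\bar m^0$.

\begin{lemma}\label{lem:select}
Let $K_0\supseteq K_1\supseteq\cdots$ be free sets, where the members of $K_n$ are supported above $n$. Then there are a block sequence with $m_l\in K_l$ and infinite sets $J_j\subseteq\omega$ such that
\begin{equation}\label{eq:J}
\lim_{j\to\infty}\ \limsup_{l\in J_j}m_l(A)=0\quad\text{for all }A\in\cI.
\end{equation}
\end{lemma}

\begin{proof}
In case (I), any block sequence with $m_l\in K_l$ works. So assume (II).

We claim that every block sequence has a subsequence for which there are countably many $A_i\in\mathcal A$ with $\sum_i\lim_l m_l(A_i)=1$. As long as some new $A\in\mathcal A$ has $\limsup_l m_l(A)>0$, pass to a subsequence along which $m_l(A)$ has a positive limit, and diagonalize at limit steps. The limits add up to at most $1$, so the process stops after countably many steps. We then have sets $A_i$, and $m_l(A)\to0$ for all other $A\in\mathcal A$. If the sum were less than $1$, we could condition $m_l$ on the complement of $\bigcup_{i<k(l)}A_i$, for $k(l)\to\infty$ slowly, and would be in case (I). This proves the claim.

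By recursion on $j$, choose a block sequence $(m_{j,l})_l$ with $m_{j,l}\in K_l$ and a finite union $I_j$ of members of $\mathcal A$ not used before, such that $\lim_l m_{j,l}(I_j)>1-2^{-j}$. To do so, start with a sequence whose mass on $\bigcup_{i<j}I_i$ tends to $0$, and apply the claim. Now interleave subsequences of these sequences, and let $J_j$ be the set of places taken from the $j$-th one. Each $A\in\cI$ is almost disjoint from almost all $I_j$, which gives~\eqref{eq:J}.
\end{proof}

Applying the lemma to tails, we see that every free block sequence has sets $J_j$ satisfying~\eqref{eq:J}. Any set of indices that has infinite intersection with infinitely many $J_j$ then gives a free subsequence.

\begin{theorem}\label{thm:tower}
There are block sequences $\bar m^\gamma$ for $\gamma<\omega_1$, and for limit $\delta$ decompositions $m^\delta_l=\frac12(m^{\delta,0}_l+m^{\delta,1}_l)$ into weights with disjoint supports, such that:
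\begin{itemize}
\item[(a)] If $\beta<\gamma$, then almost all $m^\gamma_l$ are convex combinations of terms of $\bar m^\beta$. For limit $\gamma$, the same holds for the $m^{\gamma,i}_l$.
\item[(b)] For every $A\in\cI$ there is $\gamma$ with $m^\gamma_l(A)\to0$.
\item[(c)] For every nonempty compact $K\subseteq[0,1]^\omega$ and rational $r\ge0$ there is $\gamma$ such that either some $f\in K$ satisfies $m^\gamma_l(f)\ge r$ for all $l$, or $\limsup_l\max_{f\in K}m^\gamma_l(f)\le r$.
\item[(d)] Let $M\preccurlyeq H(\omega_2)$ be countable and contain $e$, $\bar S$, $\cI$ and $(\bar m^\gamma)_{\gamma<\omega_1}$. Let $\delta=\delta_M$, and assume that $S_\delta$ splits $M$. Then for $f\in\omega^\omega\cap M$, $i<2$ and almost all $l$, there is $t\ge l$ with
\[
f(t)\le\min\supp m^{\delta,i}_l\quad\text{and}\quad[t,\max\supp m^{\delta,i}_l]\subseteq S^i_\delta.
\]
\end{itemize}
\end{theorem}

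\begin{proof}
We construct free sequences by recursion. By CH, we can treat each instance of (b) and (c) at a successor step. Let $\bar m$ be the previous sequence, with sets $J_j$ as in~\eqref{eq:J}.

\textbf{Regarding (b):} Apply Lemma~\ref{lem:select} to the sets $K_n$ of those $m_l$ that are supported above $n$ and satisfy $m_l(A)<2^{-n}$.

\textbf{Regarding (c):} For $f\in K$ let $Z_f:=\{l: m_l(f)\ge r\}$. If some $Z_f$ gives a free subsequence, we use that subsequence. Otherwise, let $K_n$ consist of the convex combinations $m$ of terms of $\bar m$ that are supported above $n$ and satisfy $\max_{f\in K}m(f)\le r+2^{-n}$. By Lemma~\ref{lem:select}, it suffices to show that $K_n$ is free.

Assume that $m(A)\ge\eta>0$ for all $m\in K_n$, where $A\in\cI$. Let $J$ be the set of $l$ such that $m_l$ is supported above $n$ and $m_l(A)<\eta$. No convex combination of these $m_l$ is in $K_n$. By the minimax theorem for finite subsets of $J$, and weak$^*$ compactness, there is a Borel probability measure on $K$ under which $m_l(f)$ has expectation at least $r+2^{-n}$ for every $l\in J$. So each $l\in J$ belongs to $Z_f$ with probability at least $2^{-n}$. Almost all $J_j$ are almost contained in $J$. Two applications of Fatou's lemma give an $f$ such that $Z_f\cap J_j$ is infinite for infinitely many $j$. Then $Z_f$ gives a free subsequence, a contradiction.

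\textbf{Regarding limits:} Let $(\delta_n)$ be increasing and cofinal in $\delta$, and let $(f_n)$ be a sequence in $\omega^\omega$ that includes all functions in $e[\delta]$. Let $K_n$ consist of all $\frac12(m^0+m^1)$ such that the weights $m^0,m^1$ have disjoint supports above $n$ and are, for each $k\le n$, convex combinations of terms of $\bar m^{\delta_k}$. Late terms of $\bar m^{\delta_n}$ show that $K_n$ is free. Define $K'_n$ by the additional demand that for each $i<2$ there is $t\ge n$ with $\max_{k\le n}f_k(t)\le\min\supp m^i$ and $[t,\max\supp m^i]\subseteq S^i_\delta$. Apply Lemma~\ref{lem:select} to the $K'_n$ if they are all free, and to the $K_n$ otherwise.

It remains to show that the $K'_n$ are free in the situation of (d). Choose sets $J_j\in M$ as in~\eqref{eq:J} for $\bar m=\bar m^{\delta_n}$. Let $t(l)$ be the largest $t$ such that $t,f_0(t),\dots,f_n(t)\le\min\supp m_l$. This is defined for almost all $l$ and tends to infinity. For each $j$, the intervals $[t(l),\max\supp m_l]$ for $l\in J_j$ form a sequence in $M$. So infinitely many of them lie in $S^0_\delta$ and infinitely many in $S^1_\delta$. Now use~\eqref{eq:J}.
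\end{proof}

By (a) and by (c) for singletons, for every bounded $f:\omega\to\mathbb R$ the limit
\[
\mu(f):=\lim_l m^\gamma_l(f)
\]
exists and has the same value for all large $\gamma$. So $\mu$ is a finitely additive probability measure that vanishes on $\cI$. Note that $\mu(f)\le\limsup_l m^\gamma_l(f)$ for every $\gamma$. For compact $K\subseteq[0,1]^\omega$, (c) gives:
\begin{equation}\label{eq:uniform}
\text{If }\sup_{f\in K}\mu(f)<r,\text{ then }\sup_{f\in K}m^\gamma_l(f)<r\text{ for all large $\gamma$ and almost all $l$.}
\end{equation}

We need a supply of independent randomness. Let $\Omega:=\omega\times[0,1]^{\omega_1}$. A set or function on $\Omega$ is \emph{measurable} if it is Borel and depends on countably many coordinates. Lebesgue null sets are ignored throughout. We identify a weight with its product with Lebesgue measure, and $A\subseteq\omega$ with $A\times[0,1]^{\omega_1}$. In this way $\mu$ is defined on all bounded measurable functions. The sets $\supp m^\gamma_l\subseteq\Omega$ are the \emph{$\gamma$-windows}. ``Almost everywhere'' (a.e.) refers to $\mu$.

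\begin{lemma}\label{lem:slow}
Let $(f_j)$ be uniformly bounded measurable functions with $\mu(f_j)\to r$. If $\gamma$ is large enough and $k(l)\to\infty$ slowly enough, then the function that equals $f_{k(l)}$ on the $l$-th $\gamma$-window, for each $l$, has integral $r$.
\end{lemma}

\begin{proof}
Take $\gamma$ with $m^\gamma_l(f_j)\to\mu(f_j)$ for all $j$. Take $k_0(l)\to\infty$ such that $|m^\gamma_l(f_j)-\mu(f_j)|<1/k_0(l)$ whenever $j<k_0(l)$. Every $k\to\infty$ which is eventually below $k_0$ works.
\end{proof}

Countably many instances of the lemma can be satisfied by the same $\gamma$ and $k$. Let $\BB$ be the algebra of measurable sets modulo $\mu$-null sets. The lemma, applied to an increasing sequence of sets, shows that $\BB$ is $\sigma$-complete and that $\mu$ is $\sigma$-additive on it. So $(\BB,\mu)$ is an ordinary probability algebra, and we can use $L^2(\BB)$ and conditional expectations. All norms are $L^2$-norms.

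For limit $\delta$ we define the two \emph{sides} and the \emph{sign} at $\delta$ by
\[
Y^i_\delta:=\bigcup_l\supp m^{\delta,i}_l,\qquad r_\delta:=1_{Y^0_\delta}-1_{Y^1_\delta}.
\]
The sides are complementary in $\BB$. For each $\gamma<\delta$ they are, up to a finite set, unions of $\gamma$-windows.

\section{Variables and markings}\label{sec:mark}

A \emph{variable} is a measurable map $y:\Omega\to H(\omega)$ such that, for some $\gamma$, the images of almost all $\gamma$-windows are finite and pairwise disjoint. The same then holds for all larger $\gamma$. We identify variables that agree a.e. Examples are the projection $v:\Omega\to\omega$ and the index $w_\gamma$ of the $\gamma$-window. A finite tuple consisting of a variable and of further variables or indicator functions is again a variable.

We write $z\le y$ if $z$ is a.e.\ a function of $y$. So $w_\gamma\le y$ for all large $\gamma$. The sets $\{y\in D\}$ form a subalgebra $\BB(y)$ of $\BB$, which is complete by Lemma~\ref{lem:slow}. The conditional expectation $\EE(f\mid y)$ onto $\BB(y)$ is computed by averaging $f$ over the fibers of $y$, inside each window of a large enough scale.

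\begin{lemma}\label{lem:diag}
Let $z_0\le z_1\le\cdots$ and $y_i$ be variables, and let $f_i$ be bounded measurable functions ($i<\omega$). Assume $z_n\le y_i$ and $\EE(f_i\mid z_n)=0$ for all $n,i$. Then there is a variable $z$ with $z_n\le z\le y_i$ and $\EE(f_i\mid z)=0$ for all $n,i$.
\end{lemma}

\begin{proof}
Replace $z_n$ by $(z_0,\dots,z_n)$, and set $z:=(l,z_{k(l)})$ on the $l$-th $\gamma$-window. Then $z_n\le z$. Write $z_n=\varphi_{n,i}(y_i)$ outside a null set $N_{n,i}$. Choose $\gamma$ and $k$ by Lemma~\ref{lem:slow}, applied for each $i$ to the sequences $(1_{N_{n,i}})_n$ and $(|\EE(f_i\mid z_n)|)_n$.
\end{proof}

Let $\Gamma$ be the group of invertible nonsingular transformations of $\Omega$ that involve only countably many coordinates and, for some $\gamma$, preserve almost all the measures $m^\gamma_l$. It acts on $(\BB,\mu)$, and on variables by $gy:=y\circ g^{-1}$. Let $\Stab(y):=\{g\in\Gamma: gy=y\}$. If $z\le y$, then $\Stab(y)\subseteq\Stab(z)$. The letter $F$ always denotes a nonempty finite subset of $\Gamma$, and $v_F$ is the variable $(hv)_{h\in F}$.

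Write $y\equiv y'$ if, for some $\gamma$, the total variation distance between the laws of $y$ and $y'$ under $m^\gamma_l$ tends to $0$. Then
\begin{equation}\label{eq:homog}
y\equiv y'\quad\text{iff}\quad gy=y'\text{ for some }g\in\Gamma.
\end{equation}
For the nontrivial direction, restrict to countably many coordinates, so that each window is a standard atomless probability space. Within a window, match as much as possible of $\{y=d\}$ with $\{y'=d\}$ by a measure isomorphism, for each value $d$, and then match the remainders. The remainders form a $\mu$-null set.

Given $y$ and $z$, use a new coordinate to draw a variable $y^*$ from the conditional law of $y$ given $z$. We call $y'$ an \emph{independent copy of $y$ over $z$} if $(z,y,y')\equiv(z,y,y^*)$. This relation is symmetric in $y$ and $y'$, and depends only on the $\equiv$-class of the triple. There are always unused coordinates, so countably many $y_i$ with $(z,y_i)\equiv(z,y)$ have a common independent copy. We say that $g$ \emph{resamples $y$ over $z$} if $g\in\Stab(z)$ and $gy$ is an independent copy of $y$ over $z$. Such $g$ exists by~\eqref{eq:homog}.

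We identify variables and elements of $\BB$ and $\Gamma$ with their $e$-least codes in $H(\omega_1)$. By the \emph{parameters} we mean $e$, $\bar S$, $\cI$ and the objects of Theorem~\ref{thm:tower}. A countable $M\preccurlyeq H(\omega_2)$ containing the parameters is called \emph{suitable}, and so is the ordinal $\delta=\delta_M$. In this case $M\cap H(\omega_1)=e[\delta]$, so $\BB_\delta:=\BB\cap M$ and $\Gamma_\delta:=\Gamma\cap M$ depend only on $\delta$. Each member of $\Gamma_\delta$ preserves almost all $\gamma$-windows for some $\gamma<\delta$. Hence
\begin{equation}\label{eq:sides}
\Gamma_\delta\text{ fixes }Y^0_\delta\text{ and }Y^1_\delta.
\end{equation}
We also set $\BB_{\omega_1}:=\BB$ and $\Gamma_{\omega_1}:=\Gamma$.

\begin{definition}
Let $\delta$ be suitable or $\omega_1$. Adjoin free generators $x_h$, for $h\in\Gamma_\delta$, to the Boolean algebra $\BB_\delta$, and extend the action of $\Gamma_\delta$ by $gx_h:=x_{gh}$. A \emph{marking over $\delta$} is a $\Gamma_\delta$-invariant finitely additive probability measure $\rho$ on this algebra which agrees with $\mu$ on $\BB_\delta$ and satisfies $\rho(x_h\triangle x_1)=0$ for all $h\in\Stab(v)\cap\Gamma_\delta$. A marking over $\omega_1$ is called \emph{global}. We write $x_F:=\bigwedge_{h\in F}x_h$.
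\end{definition}

One should read $x_h$ as ``the integer $hv$ is marked''. Markings can be restricted to smaller suitable ordinals. Completing with respect to $\rho$ gives a probability algebra $\CC_\rho\supseteq\BB_\delta$ on which $\Gamma_\delta$ acts. In $\CC_\rho$, the element $x_F$ is fixed by $\Stab(v_F)\cap\Gamma_\delta$. Conversely, suppose that $\Gamma_\delta$ acts on a probability algebra containing $\BB_\delta$, preserving the measure and extending its action on $\BB_\delta$. Then every element $\xi$ fixed by $\Stab(v)\cap\Gamma_\delta$ defines a marking, via $x_h\mapsto h\xi$.

By a \emph{constraint} we mean a non-strict linear inequality, with rational coefficients, in finitely many values of $\rho$.

\begin{lemma}\label{lem:compact}
Let $M$ be suitable and $\Lambda\in M$ a set of constraints. If some marking over $\delta_M$ satisfies $\Lambda\cap M$, then some global marking satisfies $\Lambda$.
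\end{lemma}

\begin{proof}
Being a global marking is itself expressed by a set of constraints. Add these to $\Lambda$. Every finite subset of the resulting set that lies in $M$ has a solution with values in $[0,1]$. By elementarity every finite subset has one, and Tychonoff's theorem applies.
\end{proof}

For a marking $\rho$ over $\delta$ and a variable $z\in e[\delta]$, let $E_z$ be the conditional expectation in $L^2(\CC_\rho)$ onto the algebra of elements fixed by $\Stab(z)\cap\Gamma_\delta$. If $z\le y$, then $E_zE_y=E_z$.

\begin{lemma}\label{lem:resample}
Let $\rho$ be a marking over $\delta$, let $y,z\in e[\delta]$, and let $f,f'\in L^2(\CC_\rho)$ be fixed by $\Stab(y,z)\cap\Gamma_\delta$. If $g\in\Gamma_\delta$ resamples $y$ over $z$, then $\langle f',gf\rangle=\langle f',E_zf\rangle$.
\end{lemma}

\begin{proof}
All variables and transformations in this proof are taken from $e[\delta]$, which is possible by elementarity. If $(z,y')\equiv(z,y)$, set $f(y'):=hf$, where $h\in\Stab(z)$ and $hy=y'$. This does not depend on $h$. By~\eqref{eq:homog}, $\langle f(y'),f(y'')\rangle$ has the same value $c$ for all pairs $y',y''$ that are independent copies of each other over $z$.

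For a set $X$ of $n$ pairwise independent copies, let $f_X$ be the average of $f(y')$ over $y'\in X$. If $X'$ is such a set of size $n'$, and all its members are independent of all members of $X$, then
\[
\|f_X-f_{X'}\|^2=(\|f\|^2-c)(1/n+1/n').
\]
Any two sets can be compared with a third one in this way. So $f_X$ converges, as $|X|\to\infty$, to a vector $f^*$ that does not depend on the choice of the sets. Hence $f^*$ is fixed by $\Stab(z)\cap\Gamma_\delta$. Since $E_zf_X=E_zf$, we get $f^*=E_zf$. Finally, by~\eqref{eq:homog} we have $\langle f',f(y')\rangle=\langle f',gf\rangle$ for every independent copy $y'$ of $y$. Average over such copies.
\end{proof}

Assume now that $\rho$ is global. The proof shows that $E_z$ maps $L^2(\BB)$ into itself, and the lemma applied to indicator functions gives
\begin{equation}\label{eq:real}
E_zf=\EE(f\mid z)\quad\text{for }f\in L^2(\BB).
\end{equation}
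Let $\kappa_\rho(F)$ be the least element of $\BB$ above $x_F$ in $\CC_\rho$. So for $c\in\BB$,
\[
\rho(c\wedge x_F)>0\quad\text{iff}\quad c\wedge\kappa_\rho(F)\ne0.
\]
A function of the form $\kappa_\rho$ is called a \emph{mask}. We will use the following facts.
\begin{itemize}
\item Masks satisfy $\kappa(gF)=g\kappa(F)$, and $\kappa(F')\le\kappa(F)$ for $F\subseteq F'$.
\item For $B\subseteq\omega$, the function $\kappa_B(F):=\bigwedge_{h\in F}hB$ is a mask. (Use $\xi=B\in\BB$.) If $\kappa(\{1\})\le B$, then $\kappa\le\kappa_B$.
\item The pointwise meet of two masks $\kappa_\rho$ and $\kappa_{\rho'}$ is a mask. (Use the relative product of $\CC_\rho$ and $\CC_{\rho'}$, in which $a\otimes b$ has measure $\int\EE(a\mid\BB)\EE(b\mid\BB)$, and $\xi=x_1\otimes x_1$.)
\end{itemize}

\section{Levels}\label{sec:level}

\begin{definition}
A \emph{level} is a triple $L=(\delta,\delta',\bar z)$, where $\delta<\delta'$ are suitable and $\bar z=(z_n)_{n<\omega}\in e[\delta']$ is a sequence of variables such that
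\[
\BB_\delta\subseteq\BB(z_n)\quad\text{and}\quad z_{n+1}\le gz_n\qquad\text{for all $n$ and all }g\in\Gamma_\delta.
\]
We say that $L$ \emph{starts} at $\delta$ and \emph{ends} at $\delta'$, and set $H_L:=\Gamma_{\delta'}\cap\bigcup_n\Stab(z_n)$.

The level \emph{respects} a mask $\kappa$ if $\kappa(F\cup gF)=\kappa(F)$ whenever $F\subseteq\Gamma_\delta$ and $g\in\Gamma_{\delta'}$ resamples $v_F$ over some $z_n$.
\end{definition}

Note that $H_L$ is a group which fixes $\BB_\delta$ pointwise and is normalized by $\Gamma_\delta$. Our aim is:

\begin{theorem}\label{thm:level}
Let $M^*\preccurlyeq H(\chi)$ be countable and contain the parameters, and let $\delta=\delta_{M^*}$. Then there is a level $(\delta,\delta',\bar z)$ which respects all masks in $M^*$ and satisfies $\EE(r_\delta\mid z_0)=0$.
\end{theorem}

The two demands pull in opposite directions. To respect a mask, $z_n$ has to carry much information, yet it must carry none about the side at $\delta$. We will add information in small portions, controlled by the following inequality. Assume $|f_i|\le1$ and $\EE(f_if_j\mid z)=0$ for $i\ne j$. Then for all $T_1,\dots,T_m\in\BB$,
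\begin{equation}\label{eq:bessel}
\sum_i\|\EE(f_i\mid z,T_1,\dots,T_m)\|^2\le2^m.
\end{equation}
Indeed, let $c$ range over the atoms of the algebra generated by the $T_j$. The $i$-th term is $\sum_c\int\EE(f_i1_c\mid z)^2/\EE(1_c\mid z)$, with $0/0=0$, and the conditional Bessel inequality gives $\sum_i\EE(f_i1_c\mid z)^2\le\EE(1_c\mid z)$.

Let $\cU$ be an ultrafilter on the \emph{set} $\BB$. We abbreviate $\lim_{T_1\to\cU}\cdots\lim_{T_m\to\cU}$ by $\lim_{\bar T}$. For a variable $z$ and $f\in L^2(\BB)$, put
\[
d_m(f):=\lim_{\bar T}\|f-\EE(f\mid z,T_1,\dots,T_m)\|.
\]
These are decreasing seminorms with $d_m(|f|)\le d_m(f)\le\|f\|$. So the functions with $\inf_md_m(f)=0$ form a closed sublattice of $L^2(\BB)$ containing the constants. It is therefore equal to $L^2(\AAA_\cU(z))$ for a complete subalgebra $\AAA_\cU(z)\supseteq\BB(z)$. This algebra grows with $z$. If $\cU$ is principal at $T$, then $T\in\AAA_\cU(z)$.

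\begin{lemma}\label{lem:base}
\begin{enumerate}
\item $\AAA_\cU(z)$ is generated by $\BB(z)$ and countably many sets.
\item If $f$ is bounded and $\EE(f\mid\AAA_\cU(z))=0$, then $\lim_{T\to\cU}\|\EE(f1_T\mid z)\|=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise there are $c_i\in\AAA_\cU(z)$, for $i<\omega_1$, such that $f_i:=1_{c_i}-\EE(1_{c_i}\mid z,(c_j)_{j<i})$ is never $0$. The $f_i$ are pairwise orthogonal conditionally on $z$. For some $\varepsilon>0$ and $m$, infinitely many of them satisfy $\|f_i\|>2\varepsilon$ and $d_m(f_i)<\varepsilon$. This contradicts~\eqref{eq:bessel}.

(2) Let $u_T:=1_T\,\EE(f1_T\mid z)$, and let $u$ be the weak limit of $u_T$ along $\cU$. In $\lim_{\bar T}\|\frac1m\sum_i(u_{T_i}-u)\|^2$ the mixed terms vanish, so $d_m(u)^2=O(1/m)$. Hence $u\in L^2(\AAA_\cU(z))$, and $0=\langle f,u\rangle=\lim_T\|\EE(f1_T\mid z)\|^2$.
\end{proof}

For a finite set $\Delta$ of countable limit ordinals, let $r_\Delta:=\prod_{\delta\in\Delta}r_\delta$. So $r_\Delta r_{\Delta'}=r_{\Delta\triangle\Delta'}$.

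\begin{definition}
A set $\cE$ of variables \emph{hides} $\Delta$ if $\EE(r_\Delta\mid z)=0$ for some $z\in\cE$. It is a \emph{thread} if it is upward closed, every countable subset of $\cE$ has a lower bound in $\cE$, and $\cE$ hides all but countably many $\Delta$. We set
\[
\cE[\cU]:=\{y:\ (\exists z\in\cE)\ z\le y\text{ and }\AAA_\cU(z)\subseteq\BB(y)\}.
\]
\end{definition}

A monotone real-valued function on a thread attains its infimum. The set of all variables is a thread. The $w_\gamma$ provide lower bounds, and $\EE(r_\Delta\mid w_{\min\Delta})=0$ for $\Delta\neq\emptyset$, because $r_\delta$ has mean $0$ on each $\delta$-window and later signs are a.e.\ functions of $w_\delta$.

\begin{lemma}\label{lem:thread}
\begin{enumerate}
\item If $\cE_0\supseteq\cE_1\supseteq\cdots$ are threads, then $\bigcap_n\cE_n$ is a thread, and it hides every $\Delta$ that is hidden by all $\cE_n$.
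\item If $\cE$ is a thread, then so is $\cE[\cU]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Delta$ be hidden by all $\cE_n$, and let countably many $y_i\in\bigcap_n\cE_n$ be given (possibly none). Choose $z'_n\in\cE_n$ below all $y_i$ with $\EE(r_\Delta\mid z'_n)=0$. Choose $z''_n\in\cE_n$ below all $z'_k$ with $k\ge n$. Then $z_n:=(z''_0,\dots,z''_n)\le z'_n$. Lemma~\ref{lem:diag} gives $z\in\bigcap_n\cE_n$ below all $y_i$ with $\EE(r_\Delta\mid z)=0$.

(2) For $z\in\cE$, let $c_0,c_1,\dots$ generate $\AAA_\cU(z)$ over $\BB(z)$. Apply Lemma~\ref{lem:diag} to $z_n:=(z,1_{c_0},\dots,1_{c_n})$. This gives some $z^*\in\cE[\cU]$. If $z$ lies below witnesses for countably many $y_i\in\cE[\cU]$, we can have $z^*\le y_i$ for all $i$. If $\EE(r_\Delta\mid\AAA_\cU(z))=0$, we can have $\EE(r_\Delta\mid z^*)=0$.

It remains to count the sets $\Delta$ that $\cE[\cU]$ does not hide. Put
\[
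t_m(\Delta,z):=\lim_{\bar T}\|\EE(r_\Delta\mid z,T_1,\dots,T_m)\|,
\]
which is monotone in $z$. Assume $\inf_{z\in\cE}t_m(\Delta,z)=0$ for every $m$. Then one $z\in\cE$ has $t_m(\Delta,z)=0$ for all $m$. As $|\langle r_\Delta,f\rangle|\le d_m(f)+t_m(\Delta,z)\|f\|$, we get $\EE(r_\Delta\mid\AAA_\cU(z))=0$, and so $\cE[\cU]$ hides $\Delta$.

So if uncountably many $\Delta$ are not hidden, there are $m$ and $\varepsilon>0$ such that uncountably many $\Delta$ satisfy $t_m(\Delta,z)\ge\varepsilon$ for all $z\in\cE$. Among these, choose $\Delta_i$ for $i<\omega$ such that $\cE$ hides $\Delta_i\triangle\Delta_j$ whenever $i\ne j$. A single $z\in\cE$ witnesses all of this, and the functions $r_{\Delta_i}$ contradict~\eqref{eq:bessel}.
\end{proof}

For a sequence $a$ of ultrafilters on $\BB$, of countable ordinal length, define a thread $\cE_a$ by recursion. Start with all variables, let $\cE_{a^\frown\cU}:=\cE_a[\cU]$, and take intersections at limits. The operation $\cE\mapsto\cE[\cU]$ is monotone and satisfies $\cE[\cU]\subseteq\cE$. Hence $\cE_{a^\frown b}\subseteq\cE_a\cap\cE_b$. Also $g\cE_a=\cE_{ga}$ for $g\in\Gamma$.

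\begin{proof}[Proof of Theorem~\ref{thm:level}]
Let $\cE:=\bigcap_{a\in M^*}\cE_a$. This is the intersection of a decreasing sequence of threads from $M^*$. Each of them hides $\{\delta\}$, since its countable set of exceptions is contained in $M^*$. So $\cE$ is a thread that hides $\{\delta\}$. It is invariant under $\Gamma_\delta$. The principal ultrafilters in $M^*$ show that $\BB_\delta\subseteq\BB(z)$ for all $z\in\cE$.

Fix a global marking $\rho\in M^*$ and $F\subseteq\Gamma_\delta$. Let $\xi\in L^2(\CC_\rho)$ be the indicator function of $x_F$. For a thread $\cE'$, let
\[
\operatorname{en}(\cE'):=\min_{z\in\cE'}\|E_z\xi\|^2.
\]
Smaller threads have larger energy $\operatorname{en}$. Since countably many sequences can be concatenated, $\operatorname{en}(\cE_a)$ attains a maximum as $a$ varies, and by elementarity it does so at some $a\in M^*$. On the other hand, $\cE\supseteq\cE_b$ for the concatenation $b$ of all sequences in $M^*$. Therefore
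\begin{equation}\label{eq:max}
\operatorname{en}(\cE[\cU])\le\operatorname{en}(\cE_{b^\frown\cU})\le\operatorname{en}(\cE)\quad\text{for every }\cU,\text{ in $M^*$ or not.}
\end{equation}
For all sufficiently small $z\in\cE$, the vector $E_z\xi$ has minimal norm and is independent of $z$. Call it $\xi_0$, and let $\eta:=\xi-\xi_0$. Then $\xi_0$ is fixed by $\Stab(z)$ for every $z\in\cE$. Moreover $|\eta|\le1$ and $\eta\perp\xi_0$.

\textbf{Step 1:} For all sufficiently small $z\in\cE$,
\begin{equation}\label{eq:sat}
E_z(\eta1_T)=0\quad\text{for all }T\in\BB.
\end{equation}

The quantity $\sup_T\|E_z(\eta1_T)\|$ is monotone in $z$. So if the claim fails, there is $\varepsilon>0$ such that the sets $\{T:\|E_z(\eta1_T)\|>2\varepsilon\}$, for $z\in\cE$, are nonempty. They form a filter base. Let $\cU$ be an ultrafilter containing them. Take any $y\in\cE[\cU]$, with witness $z\in\cE$, and write
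\[
\varphi_T:=\EE(1_T\mid\AAA_\cU(z)),\qquad\psi_T:=1_T-\varphi_T,\qquad u_T:=\psi_T\,E_z(\eta\psi_T).
\]
By~\eqref{eq:real},
\[
|\langle u_T,u_{T'}\rangle|\le\|\EE(\psi_T\psi_{T'}\mid z)\|=\|\EE(\psi_T1_{T'}\mid z)\|,
\]
and this tends to $0$ as $T'\to\cU$ by Lemma~\ref{lem:base}(2). So the weak limit of the $u_T$ is orthogonal to every $u_T$, and is therefore $0$. Hence $\|E_z(\eta\psi_T)\|^2=\langle\eta,u_T\rangle$ tends to $0$ along $\cU$.

It follows that $\|E_z(\eta\varphi_T)\|\ge\varepsilon$ for some $T$. Since $\varphi_T$ is $\BB(y)$-measurable, $E_z(\eta\varphi_T)=E_z(\varphi_TE_y\eta)$, and so $\|E_y\eta\|\ge\varepsilon$. Thus
\[
\|E_y\xi\|^2=\|\xi_0\|^2+\|E_y\eta\|^2\ge\operatorname{en}(\cE)+\varepsilon^2.
\]
As $y\in\cE[\cU]$ was arbitrary, this contradicts~\eqref{eq:max}.

\textbf{Step 2:} If $z\in\cE$ satisfies~\eqref{eq:sat} and $g$ resamples $v_F$ over $z$, then $\eta\cdot g\xi$ is orthogonal to $L^2(\BB)$.

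Let $y:=(z,v_F)$ and $y':=gy$. Both $\xi$ and $\eta$ are fixed by $\Stab(y)$, so $\eta\cdot g\xi$ is fixed by $\Stab(y,y')$. By~\eqref{eq:real} it suffices to test against functions $h=h(y,y')$ with values in $\{0,1\}$. Since $g\xi$ is fixed by $\Stab(y')$, we have $\langle\eta h,g\xi\rangle=\langle E_{y'}(\eta h),g\xi\rangle$. We show that $E_{y'}(\eta h)=0$.

Let $g'$ resample $y$ over $y'$, and let $y'':=g'y$. Up to $\equiv$, the variables $y,y',y''$ are conditionally independent and identically distributed given $z$. In particular, $g'$ also resamples $y$ over $z$. By Lemma~\ref{lem:resample},
\[
\|E_{y'}(\eta h)\|^2=\int\eta\cdot g'\eta\cdot h(y,y')h(y'',y')=\int\eta\cdot g'\eta\cdot Q,
\]
where $Q:=\EE(h(y,y')h(y'',y')\mid y,y'')$. The second equality uses~\eqref{eq:real} and the fact that $\eta\cdot g'\eta$ is fixed by $\Stab(y,y'')$.

On each fiber of $z$, the function $Q$ is the mean of $h(y,d)h(y'',d)$ over a random value $d$ of $y'$. The empirical mean over $n$ random values has variance at most $1/n$. So on each fiber we can fix values $d_1,\dots,d_n$ for which the mean square error is at most $1/n$. This defines indicator functions $f_i:=h(y,d_i(z))$ with $\|Q-\frac1n\sum_if_i\cdot g'f_i\|^2\le1/n$. By Lemma~\ref{lem:resample} and~\eqref{eq:sat},
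\[
\int\eta\cdot g'\eta\cdot f_i\cdot g'f_i=\langle\eta f_i,E_z(\eta f_i)\rangle=0.
\]
Letting $n\to\infty$ finishes this step.

\textbf{Step 3:} For $z$ and $g$ as in Step 2, $\kappa_\rho(F\cup gF)=\kappa_\rho(F)$.

Let $c\in\BB$ with $\int_c\xi>0$. By~\eqref{eq:sat} we have $\int_c\eta=0$, so $\int_c\xi_0>0$. As $g\xi_0=\xi_0$,
\[
\xi\cdot g\xi=\xi_0^2+\xi_0\cdot g\eta+\eta\cdot g\xi.
\]
The integral of the last term over $c$ vanishes by Step 2. For the middle term it equals $\langle\xi_0,E_z(\eta1_{g^{-1}c})\rangle=0$. So $\rho(c\wedge x_{F\cup gF})=\int_c\xi_0^2>0$, as required.

\textbf{Step 4:} There are only countably many pairs $(\rho,F)$ to consider. Choose $z_0\in\cE$ small enough for all of them, and with $\EE(r_\delta\mid z_0)=0$. Given $z_n$, let $z_{n+1}\in\cE$ be a lower bound of $\{gz_n:g\in\Gamma_\delta\}$. Finally, take a suitable $\delta'>\delta$ with $\bar z\in e[\delta']$. Every mask in $M^*$ comes from a marking in $M^*$, so this level is as required.
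\end{proof}

A \emph{chain} is a finite sequence $\cL=(L_1,\dots,L_k)$ of levels $L_j=(\delta_j,\delta'_j,\bar z^j)$ with $\delta'_j<\delta_{j+1}$. We also regard it as a set. A \emph{path} through $\cL$ is a tuple $\bar g\in\prod_jH_{L_j}$. Given $F$, set $F_0:=F$ and $F_j:=F_{j-1}\cup g_jF_{j-1}$, and define
\[
F[\bar g]:=F_k,\qquad\tau(\bar g):=\bigwedge_{j}\bigl(Y^0_{\delta_j}\wedge g_jY^1_{\delta_j}\bigr).
\]
The path is \emph{fresh for $F$} if each $g_j$ resamples $v_{F_{j-1}}$ over some term of $\bar z^j$. If $F\subseteq\Gamma_{\delta_1}$ and all levels of $\cL$ respect $\kappa$, then
\begin{equation}\label{eq:fresh}
\kappa(F[\bar g])=\kappa(F)\quad\text{for every path $\bar g$ that is fresh for $F$.}
\end{equation}

The next lemma compresses a marking, together with a chain above $\delta$, into one marking over $\delta$.

\begin{lemma}\label{lem:descent}
Let $\rho$ be a global marking, $\delta$ suitable, and $\cL$ a chain of $k$ levels that start at or above $\delta$. There is a marking $\rho^*$ over $\delta$ such that for all $c\in\BB_\delta$ and $F\subseteq\Gamma_\delta$:
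\begin{enumerate}
\item $\rho^*(c\wedge x_F)\ge\rho(c\wedge\tau(\bar g)\wedge x_{F[\bar g]})^{2^k}$ for every path $\bar g$.
\item If the left side is positive, then the right side is positive for some path that is fresh for $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$, restrict $\rho$. For $k>0$ we may assume $\delta=\delta_1$, and restrict afterwards. Let $\rho'$ be the marking over $\delta'_1$ obtained from $(L_2,\dots,L_k)$. Write $H:=H_{L_1}$, $\bar z:=\bar z^1$ and $Y^i:=Y^i_\delta$. Let $E$ be the conditional expectation onto the $H$-fixed elements of $\CC_{\rho'}$.

Form the relative product of two copies of $\CC_{\rho'}$, in which $a\otimes b$ has measure $\int E(a)E(b)$. Since $\Gamma_\delta$ normalizes $H$, its diagonal action preserves this measure. Since $H$ fixes $\BB_\delta$, we can identify $c\in\BB_\delta$ with $c\otimes1=1\otimes c$. By~\eqref{eq:sides}, the element $(x_1\wedge Y^0)\otimes(x_1\wedge Y^1)$ defines a marking $\rho^*$ over $\delta$, and
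\[
\rho^*(c\wedge x_F)=\int E(a_0)E(a_1),\qquad\text{where }a_i:=c\wedge Y^i\wedge x_F.
\]
For $g\in H$ we have $a_0\wedge ga_1=(c\wedge Y^0\wedge gY^1)\wedge x_{F\cup gF}$. The induction hypothesis applies to this element.

Both $E(a_0)$ and $E(a_1)=E(ga_1)$ are at least $E(a_0\wedge ga_1)$. So $\rho^*(c\wedge x_F)\ge\rho'(a_0\wedge ga_1)^2$, which gives (1).

For (2), note that the projections $E_{z_n}$ decrease to $E$. So $\langle a_0,E_{z_n}a_1\rangle>0$ for some $n$. Let $g\in\Gamma_{\delta'_1}$ resample $(v_F,1_c,1_{Y^0})$ over $z_n$. Then $g\in H$, it resamples $v_F$ over $z_n$, and $\rho'(a_0\wedge ga_1)>0$ by Lemma~\ref{lem:resample}. The induction hypothesis provides the rest of the path.
\end{proof}

\section{The forcing for one ideal}\label{sec:forcing}

A \emph{symmetric system} is a finite set $\cS$ of suitable models with the following properties, for $M,M',N\in\cS$:
\begin{itemize}
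\item If $\delta_M=\delta_{M'}$, there is an isomorphism $\Psi_{M,M'}:M\to M'$, and it fixes $M\cap M'$ pointwise.
\item If $\delta_M=\delta_{M'}$ and $N\in M$, then $\Psi_{M,M'}(N)\in\cS$.
\item If $\delta_N<\delta_M$, then $N\in M''$ for some $M''\in\cS$ with $\delta_{M''}=\delta_M$.
\end{itemize}
These isomorphisms fix the parameters and all hereditarily countable sets in their domains.

\begin{lemma}[\cite{AM}]\label{lem:sym}
Let $\cS$ be a symmetric system and $M\in\cS$. Then $\cS\cap M$ is a symmetric system. If $\cS'\in M$ is a symmetric system that includes $\cS\cap M$, then so is
\[
\cS\oplus_M\cS':=\cS\cup\{\Psi_{M,M'}(N):N\in\cS',\ M'\in\cS,\ \delta_{M'}=\delta_M\}.
\]
\end{lemma}

\begin{definition}
A condition of $P_\cI$ is a tuple $p=(u,B,\kappa,\cL,\cS)$ such that:
\begin{itemize}
\item[(P1)] $u\subseteq\omega$ is finite, $B\subseteq\omega$, and $\kappa$ is a mask with $\kappa\le\kappa_B$.
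\item[(P2)] $\cL$ is a chain and $\cS$ is a symmetric system.
\item[(P3)] For $N\in\cS$, each $L\in\cL$ either ends below $\delta_N$, or starts at or above $\delta_N$ and respects all masks in $N$.
\item[(P4)] For some path $\bar g$ through $\cL$, the element $\val_p(\bar g):=\tau(\bar g)\wedge\kappa(\{1\}[\bar g])$ of $\BB$ is not $0$.
\end{itemize}
We set $q\le p$ if $u_p\subseteq u_q\subseteq u_p\cup B_p$, $B_q\subseteq B_p$, $\kappa_q\le\kappa_p$, $\cL_q\supseteq\cL_p$ and $\cS_q\supseteq\cS_p$.
\end{definition}

Note that $P_\cI\subseteq H(\omega_2)$. We regard the parameters as part of $P_\cI$, so that every model containing $P_\cI$ contains them.

\begin{lemma}\label{lem:reduce}
Let $M^*\preccurlyeq H(\chi)$ be countable with $P_\cI\in M^*$, and set $M:=M^*\cap H(\omega_2)$ and $\delta:=\delta_M$. Let $p=(u,B,\kappa,\cL,\cS)$ be a condition with $M\in\cS$, and let $(D_n)_{n<\omega}\in M^*$ be a sequence of dense sets. Then there are $R\in\BB_\delta$, $F\subseteq\Gamma_\delta$, a rational $\varepsilon>0$ and a sequence $(C_n)\in M$ of closed subsets of $\mathcal P(\omega)$ such that:
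\begin{itemize}
\item[(a)] $\mu(R\wedge\kappa_A(F))<\varepsilon$ for all $A\in C_n$.
\item[(b)] $\mu(R\wedge\kappa_B(F))>2\varepsilon$. If a level of $\cL$ starts at $\delta$, then even $\mu(R\wedge\kappa_B(F)\wedge Y^i_\delta)>2\varepsilon$ for both $i<2$.
\item[(c)] If $A\subseteq B$ is finite and $A\notin C_n$, then $p$ is compatible with some $q\in D_n\cap M^*$ such that $u_q\subseteq u\cup A$.
\end{itemize}
\end{lemma}

\begin{proof}
By (P3), $\cL$ consists of a lower part $\cL^-\in M$ and an upper part $\cL^+$ whose levels start at or above $\delta$. Fix a path ${\bar g^-}{}^\frown\bar g^+$ witnessing (P4). Then $\bar g^-\in M$. Let $F:=\{1\}[\bar g^-]$ and
\[
p_0:=(u,\omega,\kappa_\omega,\cL^-,\cS\cap M)\in P_\cI\cap M.
\]
Choose a global marking $\rho$ with $\kappa_\rho=\kappa$. Let $\rho^*$ be the marking over $\delta$ that Lemma~\ref{lem:descent} gives for $\rho$ and $\cL^+$.

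Define a nonzero measure $\lambda\le\mu$ on $\BB$ by
\[
\lambda(c):=\rho\bigl(c\wedge\tau(\bar g^-)\wedge\tau(\bar g^+)\wedge x_{F[\bar g^+]}\bigr).
\]
On the metric closure of $\BB_\delta$, it has a density with respect to $\mu$. So there are $\theta>0$ and a nonzero $\Phi$ in this closure such that $\lambda(c)\ge\theta\mu(c\wedge\Phi)$ for all $c\in\BB_\delta$. Take a rational $\varepsilon>0$ with $\theta(\mu(\Phi)-\varepsilon)>2\varepsilon$, and $R\in\BB_\delta$ with $\mu(R\triangle\Phi)<\varepsilon/2$. Then $\lambda(R)>2\varepsilon$. Moreover, $\lambda(c)\ge\theta\varepsilon/2$ for all $c\in\BB_\delta$ with $\mu(c\wedge R)\ge\varepsilon$.

By Lemma~\ref{lem:descent}(1), there is therefore a rational $\theta'>0$ such that $\rho^*$ satisfies all instances in $M$ of the following constraints on an unknown marking $\rho'$:
\begin{equation}\label{eq:big}
\rho'(c\wedge\tau(\bar g^-)\wedge x_F)\ge\theta'\qquad\text{for $c\in\BB$ with }\mu(c\wedge R)\ge\varepsilon.
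\end{equation}
For $A\subseteq\omega$, let $\Lambda(n,A)$ consist of~\eqref{eq:big} and of the constraints
\begin{equation}\label{eq:kill}
\rho'(\val_q(\bar g)\wedge x_{\{1\}[\bar g]})=0,
\end{equation}
where $q\in D_n$, $q\le p_0$, $u_q\subseteq u\cup A$, and $\bar g$ is a path through $\cL_q$. Let $C_n$ be the set of $A$ such that some global marking satisfies $\Lambda(n,A)$. By Tychonoff's theorem, $A\in C_n$ iff all finite subsets of $A$ are in $C_n$. So $C_n$ is closed. The definition uses only objects from $M^*$, so $(C_n)\in M$.

\textbf{Regarding (a):} Let $\rho'$ witness $A\in C_n$, and assume $\mu(R\wedge\kappa_A(F))\ge\varepsilon$. By~\eqref{eq:big}, the path $\bar g^-$ witnesses that
\[
(u,A,\kappa_{\rho'}\wedge\kappa_A,\cL^-,\cS\cap M)
\]
is a condition below $p_0$. Extend it to $q\in D_n$, and let $\bar g$ witness (P4) for $q$. Then $0\ne\val_q(\bar g)\le\kappa_{\rho'}(\{1\}[\bar g])$, contrary to~\eqref{eq:kill}.

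\textbf{Regarding (b):} The measure $\lambda$ concentrates on $\tau(\bar g^+)\wedge\kappa_B(F[\bar g^+])$, which is below $\kappa_B(F)$. Together with $\lambda(R)>2\varepsilon$, this gives the first claim. If a level starts at $\delta$, let $g$ be the corresponding entry of $\bar g^+$. Then $\lambda$ concentrates on $\kappa_B(F)\wedge Y^0_\delta$ and also on $g(\kappa_B(F)\wedge Y^1_\delta)$. The second claim follows because $gR=R$.

\textbf{Regarding (c):} Since $A$ is finite, $\Lambda(n,A)\in M$. By Lemma~\ref{lem:compact}, $\rho^*$ violates a constraint in $\Lambda(n,A)\cap M$, which must be of the form~\eqref{eq:kill}. By elementarity we can take the corresponding $q$ and $\bar g$ in $M^*$. Let $F':=\{1\}[\bar g]$. Lemma~\ref{lem:descent}(2) gives a path $\bar h$ through $\cL^+$, fresh for $F'$, such that
\[
\tau(\bar g)\wedge\kappa_q(F')\wedge\tau(\bar h)\wedge\kappa(F'[\bar h])\ne0.
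\]
As $\kappa_q\in M$, (P3) and~\eqref{eq:fresh} give $\kappa_q(F')=\kappa_q(F'[\bar h])$. So $\bar g^\frown\bar h$ witnesses (P4) for
\[
(u_q,\ B\cap B_q,\ \kappa\wedge\kappa_q,\ \cL_q\cup\cL^+,\ \cS\oplus_M\cS_q).
\]
This tuple satisfies (P1) and (P2). Once we have checked (P3), it is a common extension of $p$ and $q$.

Let $N\in\cS\oplus_M\cS_q$. If $\delta_N\ge\delta$, then $N\in\cS$, and the new levels end below $\delta$. If $\delta_N<\delta$, then $N=\Psi_{M,M'}(N')$ for some $N'\in\cS_q$ and $M'\in\cS$; for $N\in\cS$ this follows from symmetry and $\cS\cap M\subseteq\cS_q$. For a level in $\cL_q$, the isomorphism fixes the level and transfers (P3) from $N'$ to $N$. A level in $\cL^+$ starts above $\delta_N$ and respects all masks in $M'\supseteq N$.
\end{proof}

\begin{theorem}\label{thm:step}
$P_\cI$ is $\bar S$-proper, has property $(*)$, and adds an infinite set that has finite intersection with every member of $\cI$.
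\end{theorem}

\begin{proof}
\textbf{Regarding the generic set:} Let $X$ be the union of the $u_p$ for $p\in G$. By (P4), $\mu(B_p)>0$, so $B_p$ is infinite. Any of its elements can be added to $u_p$, so $X$ is infinite. If $A\in\cI$, then $\mu(A)=0$, so replacing $B_p$ by $B_p\setminus A$ gives a condition. It forces $X\cap A\subseteq u_p$.

\textbf{Regarding properness:} Let $M^*$, $M$ and $\delta$ be as in Lemma~\ref{lem:reduce}. Every condition whose symmetric system contains $M$ is $(M^*,P_\cI)$-generic. Indeed, apply the lemma to an arbitrary extension $p$ of it, with all $D_n$ equal to a given dense $D\in M^*$. By (a) and (b), $B_p\notin C_0$. As $C_0$ is closed, some finite $A\subseteq B_p$ is not in $C_0$, and (c) applies.

Now let $p=(u,B,\kappa,\cL,\cS)\in M^*$, and let $L=(\delta,\delta',\bar z)$ be given by Theorem~\ref{thm:level}. We claim that
\[
p^+:=(u,B,\kappa,\cL\cup\{L\},\cS\cup\{M\})
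\]
is a condition. (P1)--(P3) are clear. Let $\bar g$ witness (P4) for $p$, and set $F:=\{1\}[\bar g]$ and $c:=\val_p(\bar g)$. So $c\in\BB_\delta\subseteq\BB(z_0)$. Let $g\in\Gamma_{\delta'}$ resample $(v_F,1_{Y^0_\delta})$ over $z_0$. As $L$ respects $\kappa$, we have $\val_{p^+}(\bar g^\frown g)=c\wedge Y^0_\delta\wedge gY^1_\delta$. This has measure $\mu(c)/4>0$, because $\EE(r_\delta\mid z_0)=0$. So $p^+\le p$ is a generic condition.

\textbf{Regarding splitting:} Assume that $S_\delta$ splits $M^*$. Let $\dot b\in M^*$ be a name for a sequence of nonempty finite sets whose minima tend to infinity. Let $p'\le p^+$, $i<2$ and $k<\omega$, where $u_{p'}\subseteq k$. We look for a condition compatible with $p'$ that forces some term of $\dot b$ to be contained in $S^i_\delta\setminus k$.

Let $D_t$ be the dense set of those $q$ which force that some term of $\dot b$ is contained in $[t,\max u_q]$. Apply Lemma~\ref{lem:reduce} to $p'$ and $(D_t)_{t<\omega}$. Fix a representative of $R$ in $M$, and for $A\subseteq\omega$ let
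\[
R_A:=\{x\in R:\ (hv)(x)\in A\text{ for all }h\in F\}.
\]
This set represents $R\wedge\kappa_A(F)$. The Lebesgue measure of each section of $R_A$ over a point of $\omega$ depends continuously on $A$. So~\eqref{eq:uniform} applies to the sets $R_A$ with $A\in C_t$. By (a) and elementarity, there are $\gamma<\delta$ and $f\in\omega^\omega\cap M$ such that
\begin{equation}\label{eq:small}
m^\gamma_l(R_A)<2\varepsilon\quad\text{whenever }A\in C_t\text{ and }f(t)\le\min\supp m^\gamma_l.
\end{equation}
By (b), there are infinitely many $l$ with $m^{\delta,i}_l(R_{B_{p'}})>2\varepsilon$. Take such an $l\ge k$, and write $m:=m^{\delta,i}_l$. By Theorem~\ref{thm:tower}(a) and (d), we can choose $l$ so large that:
\begin{itemize}
\item $m$ is a convex combination of terms of $\bar m^\gamma$,
\item every $h\in F$ preserves $m$, and
\item for some $t\ge l$ we have $f(t)\le\min\supp m$ and $[t,\max\supp m]\subseteq S^i_\delta$.
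\end{itemize}
Let $A:=B_{p'}\cap\supp m$. By the second item, $m(R_A)=m(R_{B_{p'}})>2\varepsilon$. So $A\notin C_t$ by~\eqref{eq:small}. By (c), $p'$ is compatible with some $q\in D_t$ such that $u_q\subseteq u_{p'}\cup A$. This $q$ forces a term of $\dot b$ into $[t,\max\supp m]\subseteq S^i_\delta\setminus k$.

\textbf{Regarding $(*)$:} Let $N_0,N_1,\Psi$ and $p=(u,B,\kappa,\cL,\cS)$ be given. Set $M_j:=N_j\cap H(\omega_2)$ and $\delta:=\delta_{M_0}=\delta_{M_1}$. The map $\Psi$ fixes the components $u$, $B$ and $\cL$ of every condition in $N_0$. For a mask $\kappa'\in N_0$ and $F\subseteq\Gamma_\delta$ we have $\Psi(\kappa')(F)=\kappa'(F)$. Using Lemma~\ref{lem:sym}, it follows that
\[
q:=(u,B,\kappa\wedge\Psi(\kappa),\cL,\{M_0,M_1\}\oplus_{M_0}\cS)
\]
is a condition below $p$ and $\Psi(p)$. As shown above, it is generic for both models.

Let $r\in P_\cI\cap N_0$ and $q'\le q,r$. By symmetry between $N_0$ and $N_1$, it suffices to show that $q'$ is compatible with $\Psi(r)$. We already have $\Psi(\cS_r)\subseteq\cS_{q'}$. So we only need to see that (P4) survives when $\kappa_{q'}$ is replaced by $\kappa_{q'}\wedge\Psi(\kappa_r)$.

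Take a path ${\bar g^-}{}^\frown\bar g^+$ witnessing (P4) for $q'$, divided at $\delta$, and let $F:=\{1\}[\bar g^-]$. By the two parts of Lemma~\ref{lem:descent}, with $c=\tau(\bar g^-)$, we may assume that $\bar g^+$ is fresh for $F$. The upper levels respect $\Psi(\kappa_r)\in M_1$, so
\[
\Psi(\kappa_r)(F[\bar g^+])=\Psi(\kappa_r)(F)=\kappa_r(F)\ge\kappa_{q'}(F[\bar g^+]).
\]
Hence the value of this path does not change.
\end{proof}

\section{Small \texorpdfstring{$\bfr$ and $\sfr$}{b and s} without small mad families}\label{sec:main}

\begin{theorem}\label{thm:main}
Assume GCH. There is a proper $\aleph_2$-cc poset forcing
\[
\bfr=\sfr=\aleph_1<\af=\cov^*(\cZ)=\cfr=\aleph_2.
\]
\end{theorem}

\begin{proof}
Fix a bijection $e_0:\omega_1\to H(\omega_1)$. For each $\delta$, use diagonalization to choose an infinite $S_\delta$ that splits the countable set $e_0[\delta]$. Then $S_{\delta_M}$ splits every countable $M\preccurlyeq H(\chi)$ containing $e_0$.

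Let $(P_\alpha,\dot Q_\alpha)_{\alpha<\omega_2}$ be a countable support iteration in which each $\dot Q_\alpha$ is of the form $P_\cI$. It is defined in $V[G_\alpha]$, always with the same $\bar S$. By induction, using Theorems~\ref{thm:pic} and~\ref{thm:step}, each $P_\alpha$ with $\alpha<\omega_2$ is $\aleph_2$-cc, has a dense subset of size at most $\aleph_2$, and forces CH and $2^{\aleph_1}=\aleph_2$. So the construction can proceed. By bookkeeping, we arrange that $\cZ$ is treated cofinally often, and that every infinite almost disjoint family of an intermediate model is treated at a later stage.

The limit is proper and $\aleph_2$-cc, and it forces $\cfr\le\aleph_2$. Every set of at most $\aleph_1$ reals in the final extension lies in an intermediate model. So Theorem~\ref{thm:step} gives $\af=\cov^*(\cZ)=\aleph_2$.

By Lemma~\ref{lem:iter}, the limit is $\bar S$-proper. Any condition and any name belong to a countable $M\preccurlyeq H(\chi)$ that contains $e_0$, $\bar S$ and the iteration. So in the final extension, for every sequence of nonempty finite sets whose minima tend to infinity, there is $\delta$ such that each of $S^0_\delta$ and $S^1_\delta$ contains infinitely many terms. Sequences of singletons show that $\{S_\delta:\delta<\omega_1\}$ is a splitting family. The sequences of intervals $[n,n+f(n)]$ show that no $f$ dominates all the functions $n\mapsto\min(S_\delta\setminus n)$. Thus $\bfr=\sfr=\aleph_1$.
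\end{proof}

\section{Consequences and variants}\label{sec:var}

\subsection{All assignments of two values}

\begin{cor}
An assignment of the values $\aleph_1$ and $\aleph_2$ to $\bfr,\sfr,\df,\af$ is consistent (relative to ZFC) iff it satisfies $\bfr\le\af\le\df$ and $\sfr\le\df$.
\end{cor}

\begin{proof}
For these two values, $\af\le\df$ is the theorem of~\cite{PG}. The other inequalities are classical. Seven assignments remain. CH and MA with $\cfr=\aleph_2$ give the two constant ones. In the Cohen model only $\df$ is $\aleph_2$, and in the Hechler model only $\sfr$ is $\aleph_1$, see~\cite{Blass}. The two assignments with $\bfr<\sfr$ are realized in~\cite{Sh84}. The last one is given by Theorem~\ref{thm:main}.
\end{proof}

\subsection{Splitting into infinitely many pieces}

Let $\sfr_\omega$ be the least size of a family in which any countably many infinite sets are split by a single member. Let $\sfr(\mathfrak{pr})$ be the least size of a family of partitions of $\omega$ into infinitely many pieces such that every infinite set meets all pieces of one of them in infinite sets. Raghavan~\cite{Rag} proved $\cov^*(\cZ)\le\max\{\bfr,\sfr(\mathfrak{pr})\}$.

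\begin{cor}
It is consistent that $\bfr=\sfr_\omega<\sfr(\mathfrak{pr})$.
\end{cor}

\begin{proof}
In the model of Theorem~\ref{thm:main}, Raghavan's inequality gives $\sfr(\mathfrak{pr})=\aleph_2$. The sets $S_\delta$ witness $\sfr_\omega=\aleph_1$, since countably many names fit into one model $M$.
\end{proof}

\subsection{Cicho\'n's diagram}

Under CH, Cohen and random forcing satisfy $(*)$, as they are ccc and their conditions are coded by reals. They are also $\bar S$-proper. For Cohen forcing, every condition belongs to $M$, so below any condition we can list possible terms of a name inside $M$. For random forcing, given a sequence of finite sets in $M[G]$ whose minima tend to infinity, there is $f\in M$ such that every interval $[n,f(n)]$ contains a term.

We may therefore add Cohen and random reals cofinally often, which gives:

\begin{cor}
In Theorem~\ref{thm:main} we can additionally force $\cov(\Null)=\cov(\Meager)=\aleph_2$. Then $\add(\Null)$, $\add(\Meager)$ and $\bfr$ are the only characteristics in Cicho\'n's diagram with value $\aleph_1$.
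\end{cor}

\section{Open questions}\label{sec:q}

The measure is built using CH, and the iteration has countable support. So the method is limited to $\cfr=\aleph_2$.

\begin{question}
Is $\bfr=\sfr=\aleph_1$ consistent with $\af\ge\aleph_3$?
\end{question}

The submodel technique of~\cite{GKMS} is applied there to ccc posets, whereas our iterands rely on countable models as side conditions. A ccc version of the construction would be a natural first step toward the following.

\begin{question}
Is Cicho\'n's maximum consistent together with $\sfr<\bfr<\af<\non(\Meager)$?
\end{question}

\end{document}
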